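\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\pmp}{p{$.$}m{$.$}p{$.$}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Borel}{\mathcal{B}}
\newcommand{\sinv}{\mathscr{I}}
\newcommand{\salg}{\sigma\text{-}\mathrm{alg}}
\newcommand{\sH}{\mathrm{H}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\given}{\mathbin{|}}
\newcommand{\symd}{\triangle}

\begin{document}

\title{Direct products and Rokhlin entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
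\keywords{Rokhlin entropy, sofic entropy, weak containment, parity check shift, Pinsker algebra, subgroup formula}
\subjclass[2020]{37A35, 37A15}

\begin{abstract}
Seward proved that Rokhlin entropy is unchanged by taking a direct product with, and conditioning on, an action which is weakly contained in all free actions. We show that the conjectured extension to arbitrary actions is false for every non-abelian free group. The proof rests on a new lower bound to Rokhlin entropy, which is asymptotically exact for parity check shifts. We also use this bound to disprove additivity, the Pinsker product formula, and the subgroup formula, and to separate Rokhlin entropy from sofic entropy for all sofic approximations at once.
\end{abstract}
\maketitle

\section{Introduction} \label{sec:intro}

Two extensions of Kolmogorov--Sinai entropy are available for probability-measure-preserving ({\pmp}) actions of non-amenable groups: the sofic entropy of Bowen \cite{B10b} and the Rokhlin entropy of Seward \cite{S19}. The first never exceeds the second. It has been an open problem whether they agree for free actions whose sofic entropy is not $-\infty$ \cite{S16,AS}, and lower bounds to the Rokhlin entropy of specific free actions have come from sofic entropy (see \cite{ABS}). In this paper we give a lower bound of a different kind. It settles this problem, and several others from \cite{S16}, in the negative.

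Let $G \acts (X,\mu)$ be a {\pmp} action of a countable group, and let $\cF$ be a $G$-invariant sub-$\sigma$-algebra of the Borel $\sigma$-algebra $\Borel(X)$. The \emph{Rokhlin entropy} relative to $\cF$ is
$$h_G(X,\mu \given \cF) = \inf \Big\{ \sH(\beta \given \cF \vee \sinv_G) : \salg_G(\beta) \vee \cF \vee \sinv_G = \Borel(X) \Big\}.$$
Here $\beta$ runs over countable partitions, $\salg_G(\beta)$ is generated by the translates of $\beta$, and $\sinv_G$ consists of the invariant sets. We omit $\cF$ when it is trivial. For an ergodic action, $h_G(X,\mu)$ is the infimum of the Shannon entropies of the generating partitions.

Seward proved in \cite[Theorem 1.2]{S16} that if $G$ is infinite and $G \acts (X,\mu)$ is free, then
\begin{equation} \label{eqn:prod}
h_G(X \times Y, \mu \times \nu \given \Borel(Y)) = h_G(X,\mu)
\end{equation}
for every action $G \acts (Y,\nu)$ which is weakly contained in all free actions of $G$. He put forward the conjecture that (\ref{eqn:prod}) holds for all pairs of free actions, as it does when $G$ is amenable.

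Our counterexamples are built from the following actions. Let $k \geq 5$ and $m \geq 1$. A \emph{check system of type $(k,m)$} for $G$ consists of a decomposition $G = A * \Lambda$, with $A$ a countably infinite sofic group, and $k$-element sets $S_1, \ldots, S_m \subseteq \Lambda$ containing $1$, such that the sets $S_j \setminus \{1\}$ partition a free basis of $\Lambda$. For instance, any free group of rank greater than $m(k-1)$ has one. The associated \emph{parity check shift} is the shift action of $G$ on the compact group
$$X = \Big\{ x \in \F_2^G : \sum_{s \in S_j} x(gs) = 0 \text{ for all } g \in G \text{ and } 1 \leq j \leq m \Big\}$$
with its Haar measure $\mu$. It is free and mixing. Write $\sH_2(p) = -p \log p - (1-p) \log(1-p)$, and for $0 \leq t \leq 1$ set
$$J(t) = \log 2 - \sH_2\Big( \frac{1 - \sqrt{t}}{2} \Big) = \sum_{n \geq 1} \frac{t^n}{2n(2n-1)}.$$
The function $J$ is continuous, convex, and increasing, with $J(t) \geq t/2$ and $J(1) = \log 2$. All of our results depend on the following computation.

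\begin{thm} \label{intro:limit}
Let $G_i \acts (X_i,\mu_i)$ be parity check shifts of types $(k_i,m_i)$. If $k_i \to \infty$ and $m_i^{-1/k_i} \to \lambda \in (0,1]$, then
$$\lim_{i \to \infty} h_{G_i}(X_i,\mu_i) = J(\lambda).$$
In particular, for fixed $m$ the Rokhlin entropy tends to $\log 2$ as $k \to \infty$.
\end{thm}

Thus the checks can be almost useless for constructing a small generating partition. They become very useful once an independent action prescribes an order in which to solve them. This gives our main theorem, in which $F_2$ denotes the free group of rank two.

\begin{thm} \label{intro:prod}
Let $G$ be a countable sofic group with a finite-index subgroup of the form $B * F_2$. Then there are free ergodic {\pmp} actions $G \acts (X,\mu)$ and $G \acts (Y,\nu)$ with $h_G(X,\mu) > 0$ and
$$h_G(X \times Y, \mu \times \nu \given \Borel(Y)) = h_G(X \times Y, \mu \times \nu) = h_G(Y,\nu) = 0.$$
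For every $\epsilon > 0$, if $G$ is free of sufficiently large rank then $X$ can be chosen to be a parity check shift with $h_G(X,\mu) > \log 2 - \epsilon$.
\end{thm}

The group $B$ may be trivial, so the theorem covers all countable non-abelian free groups. By Stallings' theorem it also covers all finitely generated residually finite groups with infinitely many ends.

Two further questions from \cite{S16} are whether Rokhlin entropy is additive, and whether the outer Pinsker algebra $\Pi$ (see Section \ref{sec:pre}) of a product is the join of those of the factors. The latter holds under weak containment assumptions \cite[Theorem 1.9, Corollary 1.10]{S16}. The analogous questions for sofic entropy were studied by Austin \cite{A16} and Hayes \cite{H21}.

\begin{cor} \label{intro:pinsk}
The actions in Theorem \ref{intro:prod} satisfy
$$h_G(X \times Y, \mu \times \nu) < h_G(X,\mu) + h_G(Y,\nu) \quad \text{and} \quad \Pi(\mu \times \nu) \neq \Pi(\mu) \vee \Pi(\nu).$$
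\end{cor}

We next ask how far the assumption on $Y$ can be relaxed. An ergodic action which is weakly contained in all free actions of a non-amenable group has strong spectral properties. Our partial converse to Seward's theorem recovers some of them from (\ref{eqn:prod}) alone. We call an action \emph{strongly ergodic} if it has no asymptotically invariant sequence of sets with measures bounded away from $0$ and $1$.

\begin{thm} \label{intro:conv}
Let $G$ be a countable non-abelian free group and let $G \acts (Y,\nu)$ be an ergodic {\pmp} action. Assume that (\ref{eqn:prod}) holds for every free ergodic action $G \acts (X,\mu)$. Then $G \acts (Y,\nu)$ is weakly mixing, and every non-abelian subgroup of $G$ acts strongly ergodically on $(Y,\nu)$.
\end{thm}

On the other hand, weak containment of actions cannot be replaced by containment of unitary representations.

\begin{thm} \label{intro:temp}
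Let $\epsilon > 0$ and let $G$ be a countable free group of sufficiently large rank. Then there are free mixing actions $G \acts (X,\mu)$ and $G \acts (Y,\nu)$, whose Koopman representations on the mean-zero functions embed into a multiple of the regular representation, such that
$$h_G(X \times Y, \mu \times \nu \given \Borel(Y)) < \epsilon \cdot h_G(X,\mu).$$
\end{thm}

For a subgroup $\Gamma \leq G$ of finite index, the conjectured subgroup formula asserts that $h_\Gamma(X,\mu) = |G : \Gamma| \cdot h_G(X,\mu)$ for free actions. Seward related it to (\ref{eqn:prod}) in \cite[Theorem 1.6]{S16}. We show that it fails for every proper finite-index subgroup of a non-abelian free group. In fact the trivial inequality $h_G \leq h_\Gamma$ cannot be improved by any constant factor.

\begin{thm} \label{intro:sub}
Let $G$ be a countable non-abelian free group, let $\Gamma \leq G$ have finite index, and let $\epsilon > 0$. Then there is a free ergodic {\pmp} action $G \acts (X,\mu)$ with
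$$0 < h_G(X,\mu) \leq h_\Gamma(X,\mu) \leq (1 + \epsilon) \cdot h_G(X,\mu) < \infty.$$
\end{thm}

Our last result concerns sofic entropy $h_G^\Sigma$. The gap below cannot be closed by choosing a better sofic approximation.

\begin{thm} \label{intro:sofic}
Let $G$ be a countable non-abelian free group and let $\epsilon > 0$. Then there is a free ergodic {\pmp} action $G \acts (X,\mu)$ with $0 < h_G(X,\mu) < \infty$ and
$$0 \leq \sup_\Sigma h_G^\Sigma(X,\mu) \leq \epsilon \cdot h_G(X,\mu),$$
where the supremum is over all sofic approximations $\Sigma$ to $G$.
\end{thm}

To prove the lower bound in Theorem \ref{intro:limit}, we reveal the translates of a generating partition $\beta$ gradually and stop when $x(1)$ is only partly known. A certain functional $\Phi$ starts below $\sH(\beta)$ and does not increase along the way. At the stopping point the checks have not yet helped, and this forces $\Phi$ to be large.

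Several ingredients come from earlier work. The functional $\Phi$ is a variant of the one defining Bowen's f-invariant. Its monotonicity and its value on Markov processes are modelled on \cite{B10a,B10c}, and related entropy inequalities appear in \cite{BS}. Austin, Bowen, and Shriver \cite{ABS} studied parity check shifts over free products of finite cyclic groups and computed their sofic entropy along typical sofic approximations. Solving checks in the order given by a height function is the idea behind spatial coupling in coding theory \cite{KRU}. The closest analogues of our argument concern cost. The group without fixed price in \cite{OAI} uses a height extension for its upper bound, and Bursics, Greb\'{i}k, and Vidny\'{a}nszky \cite{BGV} stop a filling process at an intermediate density in order to apply Bowen's entropy inequality.

Our method needs a tree. We do not know whether Theorem \ref{intro:prod} holds for every non-amenable sofic group, or whether the assumption of Theorem \ref{intro:conv} implies that $Y$ is weakly contained in all free actions.

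\section{Preliminaries} \label{sec:pre}

Probability spaces are standard, partitions are countable, logarithms are natural, and null sets are ignored. We write $\gamma \leq \gamma'$ when $\gamma'$ refines $\gamma$. Given an action of $G$, a partition $\gamma$, and a finite set $T \subseteq G$, put $\gamma_T = \bigvee_{t \in T} t \cdot \gamma$. For a function $f$ put $f_g(x) = f(g^{-1} \cdot x)$. Shift actions are given by $(g \cdot x)(t) = x(g^{-1}t)$, so if $\alpha$ records $x(1)$ then $\alpha_T$ records $x|_T$.

Partitions of finite entropy carry the Rokhlin metric $\sH(\gamma \given \gamma') + \sH(\gamma' \given \gamma)$. Shannon entropy, joins, and the maps $\gamma \mapsto \gamma_T$ are continuous in this metric. If an increasing sequence of $\sigma$-algebras generates $\Borel(X)$, then the finite partitions measurable with respect to one of them are dense. We use two standard properties of the Kullback--Leibler divergence of probability measures on a finite set:
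\begin{align}
\KL(P \| Q) & \geq -\log Q(E) \quad \text{whenever } P(E) = 1, \label{eqn:kl1}\\
\int f \, dP & \leq \KL(P \| Q) + \log \int e^f \, dQ. \label{eqn:kl2}
\end{align}

For $\cC \subseteq \Borel(X)$, the \emph{outer Rokhlin entropy} $h_{G,\mu}(\cC \given \cF)$ is defined in the same way as $h_G(X,\mu \given \cF)$, except that $\salg_G(\beta) \vee \cF \vee \sinv_G$ is only required to contain $\cC$. The \emph{outer Pinsker algebra} $\Pi(\mu)$ is the largest invariant sub-$\sigma$-algebra having outer Rokhlin entropy zero. We will use the following form of sub-additivity.

\begin{lem}[Alpeev--Seward \cite{AS}] \label{lem:subadd}
If $\cF \subseteq \cF'$ are $G$-invariant sub-$\sigma$-algebras and $\cC \subseteq \Borel(X)$, then
$$h_{G,\mu}(\cC \given \cF) \leq h_{G,\mu}(\cF' \given \cF) + h_{G,\mu}(\cC \given \cF').$$
In particular, $h_{G,\mu}(\gamma' \given \cF) \leq h_{G,\mu}(\gamma \given \cF) + \sH(\gamma' \given \salg_G(\gamma) \vee \cF)$ for all partitions $\gamma$ and $\gamma'$.
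\end{lem}

By Bowen's computation of sofic entropy \cite{B10b}, a Bernoulli shift with finite base over an infinite sofic group has Rokhlin entropy equal to the Shannon entropy of its base. We need the corresponding fact for outer entropy.

\begin{lem} \label{lem:bern}
Let $A \acts (\Omega,\PP)$ be a Bernoulli shift over a countably infinite sofic group, and let $\omega$ be a finite partition depending only on the coordinate at $1$. Then $h_{A,\PP}(\omega) = \sH(\omega)$.
\end{lem}

\begin{proof}
One inequality is trivial. For the other, suppose $\omega \subseteq \salg_A(\beta)$ with $\sH(\beta) < \infty$, and fix $\epsilon > 0$. Choose a finite $T \subseteq A$ with $\sH(\omega \given \beta_T) < \epsilon$. By density, there are a finite partition $\omega' \geq \omega$ depending only on the coordinate at $1$, and a partition $\beta' \subseteq \salg_A(\omega')$, with $\sH(\beta') < \sH(\beta) + \epsilon$ and $\sH(\omega \given \beta'_T) < \epsilon$. The Bernoulli factor generated by $\omega'$ has Rokhlin entropy $\sH(\omega')$. Applying Lemma \ref{lem:subadd} in that factor gives
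$$\sH(\omega') \leq \sH(\beta') + \sH(\omega \given \beta'_T) + \sH(\omega' \given \omega).$$
Hence $\sH(\omega) \leq \sH(\beta) + 2\epsilon$.
\end{proof}

Let $G_1 \leq G$ have index $n < \infty$. The action \emph{induced} from $G_1 \acts (X_1,\mu_1)$ is the action of $G$ on the disjoint union $X = \bigsqcup_{t G_1 \in G/G_1} t \cdot X_1$ which extends the given action on $X_1$, with mass $1/n$ on each piece. It is free and ergodic if the given action is.

\begin{lem} \label{lem:ind}
Let $G$ be infinite, and let $G \acts (X,\mu)$ be induced from a free ergodic action $G_1 \acts (X_1,\mu_1)$ of a subgroup of index $n$. Then $h_G(X,\mu) = \frac{1}{n} h_{G_1}(X_1,\mu_1)$, and for every {\pmp} action $G \acts (Y,\nu)$
$$h_G(X \times Y, \mu \times \nu \given \Borel(Y)) \leq \frac{1}{n} \, h_{G_1}(X_1 \times Y, \mu_1 \times \nu \given \Borel(Y)).$$
\end{lem}

\begin{proof}
Let $T$ be a set of left coset representatives, and let $\cC$ be generated by the sets $t \cdot X_1$. Every non-null $E \subseteq X_1$ satisfies $G_1 \cdot E = X_1$, so $\cC \subseteq \salg_G(\{E, X \setminus E\})$. As $E$ may be arbitrarily small, $h_{G,\mu}(\cC) = 0$.

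Suppose that $\beta_1$ generates $G_1 \acts X_1 \times Y$ relative to $\Borel(Y) \vee \sinv_{G_1}$. Extend it to a partition $\beta$ of $X \times Y$ by adding one class. The $G_1$-invariant subsets of $X_1 \times Y$ are the traces of the $G$-invariant subsets of $X \times Y$. So $\beta$ generates relative to $\cC \vee \Borel(Y) \vee \sinv_G$, and its entropy given this $\sigma$-algebra is $\frac{1}{n} \sH(\beta_1 \given \Borel(Y) \vee \sinv_{G_1})$. Lemma \ref{lem:subadd} now gives the displayed inequality. Taking $Y$ trivial gives $h_G(X,\mu) \leq \frac{1}{n} h_{G_1}(X_1,\mu_1)$.

Conversely, let $\beta$ generate $G \acts X$. Since $G = G_1 T^{-1}$, the restriction of $\beta_{T^{-1}}$ to $X_1$ generates $G_1 \acts X_1$. Its entropy is at most $\sum_{t \in T} \sH_{\mu_1}(t^{-1} \cdot \beta) = n \sH(\beta \given \cC) \leq n \sH(\beta)$.
\end{proof}

We close with the definition of sofic entropy for an invariant measure $\mu$ on $L^G$, with $L$ finite. A sofic approximation $\Sigma$ is a sequence of maps $\sigma_i : G \to \Sym(V_i)$, with $V_i$ finite and $|V_i| \to \infty$. Writing $v \cdot g = \sigma_i(g^{-1}) v$, one requires that for fixed $g, g' \in G$ with $g \neq 1$, all but $o(|V_i|)$ points satisfy $(v \cdot g) \cdot g' = v \cdot (gg')$ and $v \cdot g \neq v$. The \emph{empirical measure} of $z \in L^{V_i}$ is the law of $(z(v \cdot g))_{g \in G}$ for a uniformly random $v \in V_i$. Then
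$$h_G^\Sigma(L^G,\mu) = \inf_{\mathcal{O}} \limsup_{i \to \infty} \frac{1}{|V_i|} \log \big| \{ z \in L^{V_i} : \text{the empirical measure of } z \text{ lies in } \mathcal{O} \} \big|,$$
where $\mathcal{O}$ runs over the weak$^*$ neighborhoods of $\mu$.

\section{Parity check shifts} \label{sec:check}

We first note that check systems are plentiful.

\begin{lem} \label{lem:exist}
Let $G$ be as in Theorem \ref{intro:prod}. For every type $(k,m)$, some finite-index subgroup of $G$ has a check system of that type.
\end{lem}

\begin{proof}
Write $F_2 = \langle a, t \rangle$ and put $n = m(k-1)$. Map $B * F_2$ onto $\Z/n\Z$ by sending $t$ to $1$ and killing $B$ and $a$. The kernel is the free product of $\langle t^n \rangle$, the groups $t^i B t^{-i}$, and the groups $\langle t^i a t^{-i} \rangle$, for $0 \leq i < n$. Use the elements $t^i a t^{-i}$ as the basis of $\Lambda$, and let $A$ be the free product of the other factors.
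\end{proof}

From now until the end of Section \ref{sec:lower}, fix a check system of type $(k,m)$ for $G = A * \Lambda$. Let $G \acts (X,\mu)$ be its parity check shift, and let $\alpha$ be the partition recording $x(1)$.

Form a graph $\cT$ with three kinds of nodes: the \emph{sites} $g \in G$, the \emph{checks} $g S_j$ (indexed by the pairs $(g,j)$), and the cosets $gA$. Join each site to the $mk$ checks and the one coset containing it. If we contract each edge from $g$ to $g S_j$, what remains is an edge from $g$ to $gA$ and an edge from $g$ to $gs$ for each basis element $s$ of $\Lambda$. This is a tree by the normal form theorem for free products. Hence $\cT$ is a tree.

For $U \subseteq G$, let $\overline{U}$ be the subgraph consisting of $U$ and all edges and nodes incident to $U$. Call $U$ \emph{connected} if $\overline{U}$ is connected. For $P \subseteq G$ put
$$n_P(U) = |\{ g \in G : gP \subseteq U \}|.$$

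Deleting the node $A$ splits the sites into \emph{branches} $a G'$, $a \in A$, where $G'$ is the branch containing $1$. Every check lies in a single branch. So the restrictions of $x$ to the branches are independent, and $A \acts (X,\mu)$ is a Bernoulli shift whose coordinate at $1$ is $x|_{G'}$.

\begin{lem} \label{lem:rank}
Any four distinct coordinates of $x$ are independent and uniform. If $U \subseteq G$ is finite and connected, then
$$\sH(\alpha_U) = \Big( |U| - \sum_{j=1}^m n_{S_j}(U) \Big) \log 2.$$
\end{lem}

\begin{proof}
Identify checks with their indicator vectors. The restriction $x|_U$ is uniform on a subspace of $\F_2^U$, whose annihilator consists of the sums of checks supported in $U$.

Let $\mathcal{K}$ be a non-empty finite set of checks. These checks and their sites form a forest with at least $k$ leaves, and each leaf is a site in the support of $\sum \mathcal{K}$. So the checks are linearly independent, and the first assertion holds because $k \geq 5$.

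Now suppose that $\sum \mathcal{K}$ is supported in a connected set $U$. It suffices to show that every member of $\mathcal{K}$ is contained in $U$. If not, choose $c \in \mathcal{K}$ as far from $\overline{U}$ as possible among the members not contained in $U$. Then $c$ has a site $g \notin U$ which is farther from $\overline{U}$ than $c$ is. The other checks containing $g$ are farther still, so they are not in $\mathcal{K}$. Thus $g$ is in the support of $\sum \mathcal{K}$, a contradiction.
\end{proof}

\begin{lem} \label{lem:mix}
The action $G \acts (X,\mu)$ is free and mixing, and its Koopman representation on the mean-zero functions embeds into a multiple of the regular representation. The same holds for every finite power of this action.
\end{lem}

\begin{proof}
Given $g \neq 1$, choose infinitely many disjoint pairs $\{t, gt\}$. The events $x(t) = x(gt)$ have probability $1/2$ and are pairwise independent, so almost surely one of them fails. This proves freeness.

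Take a finite subtree of $\cT$ containing a site, and let $U$ consist of its sites together with all sites of its checks. Then $U$ is connected, and any check meeting $U$ twice is contained in $U$. Such sets exhaust $G$. For all but finitely many $g$ the sets $U$ and $gU$ are disjoint. Join them by a geodesic, and let $U'$ be the union of $U$, $gU$, and the sites of this geodesic. A check contained in neither $U$ nor $gU$ has at most $1 + 1 + 2 < k$ sites in $U'$. Since $U'$ is connected, the previous proof shows that every sum of checks supported in $U \cup gU$ is a sum of checks each contained in $U$ or in $gU$. So $\alpha_U$ and $\alpha_{gU}$ are independent.

This independence passes to finite powers. It implies mixing, and it implies that every non-trivial character has finite stabilizer. The non-trivial characters form an orthonormal basis for the mean-zero functions which is permuted by $G$, and the claim about representations follows.
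\end{proof}

\section{A monotone functional} \label{sec:phi}

It will be convenient to have extra randomness. Let $(\Omega,\PP)$ be the product of $(X,\mu)$ with the Bernoulli shift over $G$ whose base is $[0,1]^2$ with Lebesgue measure. We call the new coordinates $(u(g), u'(g))$ the \emph{labels}. A \emph{label partition} is a finite partition depending only on $(u(1), u'(1))$. Note that $A \acts (\Omega,\PP)$ is again a Bernoulli shift, whose coordinate at $1$ is the restriction of $(x,u,u')$ to $G'$.

For a partition $\gamma$ of $\Omega$ with finite entropy, define
$$C_j(\gamma) = k \sH(\gamma) - \sH(\gamma_{S_j}) \geq 0, \qquad \Phi(\gamma) = h_{A,\PP}(\gamma) - \sum_{j=1}^m C_j(\gamma).$$
Clearly $\Phi(\gamma) \leq \sH(\gamma)$. By Lemma \ref{lem:subadd}, $\Phi$ is continuous in the Rokhlin metric. Set
$$D = A \cup \bigcup_{j=1}^m S_j^{-1} S_j.$$
This is a symmetric generating set for $G$, and two sites $g$ and $g'$ have a common neighbor in $\cT$ exactly when $g^{-1} g' \in D$.

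\begin{lem} \label{lem:mono}
Let $\gamma \leq \gamma'$ be partitions of finite entropy. Then
\begin{enumerate}
\item[\rm (i)] $\Phi(\gamma') \leq \Phi(\gamma) + \sH(\gamma' \given \gamma)$;
\item[\rm (ii)] if $\gamma' \leq \gamma \vee d \cdot \gamma$ for some $d \in D$, then $\Phi(\gamma') \leq \Phi(\gamma)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\delta = \sH(\gamma' \given \gamma)$. Lemma \ref{lem:subadd} gives $h_{A,\PP}(\gamma') \leq h_{A,\PP}(\gamma) + \delta$. For each $j$,
\begin{equation} \label{eqn:mono}
C_j(\gamma') - C_j(\gamma) = k\delta - \sH(\gamma'_{S_j} \given \gamma_{S_j}) \geq \sum_{s \in S_j} \Big( \delta - \sH(s \cdot \gamma' \given \gamma_{S_j}) \Big),
\end{equation}
and every summand is non-negative. This proves (i). In (ii), if $d \in A$ then $\gamma$ and $\gamma'$ generate the same $A$-invariant $\sigma$-algebra, so the term $h_{A,\PP}$ does not change. If $d = s^{-1} s'$ with $s, s' \in S_j$, then $s \cdot \gamma' \leq \gamma_{S_j}$. So one summand in (\ref{eqn:mono}) equals $\delta$, which offsets the increase in $h_{A,\PP}$.
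\end{proof}

Fix a sequence $d_1, d_2, \ldots$ in which every element of $D$ occurs infinitely often. Put $T_0 = \{1\}$ and $T_n = T_{n-1} \cup d_n T_{n-1}$. These sets increase to $G$. The elements of $T_n$ are the products $d_{i_r} \cdots d_{i_1}$ with $n \geq i_r > \cdots > i_1$. Initial and final segments of such products are again in $T_n$, so both $T_n$ and $T_n^{-1}$ are connected.

\begin{lem} \label{lem:euler}
Let $\zeta$ be a label partition and put $\omega = \alpha \vee \zeta$. Then for every $n$
$$\Phi(\omega_{T_n}) \geq \sH(\zeta) + (1-m) \log 2.$$
\end{lem}

\begin{proof}
Write $T = T_n$ and $U = AT \cap G'$. The sets $T$, $S_j T$, and $U$ are finite and connected. Since $AT = AU$ and $\omega_U$ depends only on the branch $G'$, Lemma \ref{lem:bern} gives $h_{A,\PP}(\omega_T) = \sH(\omega_U)$. For finite connected $V$, Lemma \ref{lem:rank} gives
$$\sH(\omega_V) = (\sH(\zeta) + \log 2) \cdot n_{\{1\}}(V) - \log 2 \cdot \sum_{i=1}^m n_{S_i}(V).$$
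Therefore
$$\Phi(\omega_T) = (\sH(\zeta) + \log 2) \cdot \chi_{\{1\}} - \log 2 \cdot \sum_{i=1}^m \chi_{S_i},$$
where
$$\chi_P = n_P(U) + \sum_{j=1}^m \big( n_P(S_j T) - k \cdot n_P(T) \big).$$
It remains to show that $\chi_{\{1\}} = 1$ and $\chi_{S_i} \leq 1$.

Let $P$ be $\{1\}$ or one of the $S_i$. Let $\cT'$ be the image of $\cT$ under inversion. Its nodes are the sites $g$, the sets $S_j^{-1} g$, and the cosets $Ag$. Since $T^{-1}$ is connected, for each $p \in P$ the set $T p^{-1}$ together with its incident edges and nodes is a finite subtree of $\cT'$. The intersection $I$ of these subtrees over $p \in P$ is a tree or is empty, and it is non-empty if $P = \{1\}$.

A site $g$ lies in $I$ if and only if $gP \subseteq T$. A node $S_j^{-1} g$ lies in $I$ if and only if $gP \subseteq S_j T$. A node $Ag$ lies in $I$ if and only if $gP \subseteq AT$. Each coset $Ag$ has exactly one representative $g \in G'$, and for that representative $gP \subseteq G'$. So $I$ contains $n_P(U)$ cosets. Finally, each edge of $I$ is incident to exactly one site, and all $mk+1$ edges at a site of $I$ lie in $I$. The number of nodes of $I$ minus the number of edges is thus
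$$n_P(T) + \sum_{j=1}^m n_P(S_j T) + n_P(U) - (mk+1) \cdot n_P(T) = \chi_P.$$
This number is $1$ if $I$ is non-empty and $0$ otherwise.
\end{proof}

\begin{cor} \label{cor:floor}
If $\zeta$ is a label partition and $\gamma \geq \alpha \vee \zeta$ has finite entropy, then
$$\Phi(\gamma) \geq \sH(\zeta) + (1-m) \log 2.$$
\end{cor}

\begin{proof}
By density and continuity, we may assume that $\gamma \leq \omega'_{T_n}$ for some $n$, where $\omega' = \alpha \vee \zeta'$ and $\zeta' \geq \zeta$ is a label partition. The partitions $\gamma \vee \omega'_{T_i}$, $0 \leq i \leq n$, lead from $\gamma \vee \zeta'$ to $\omega'_{T_n}$, and Lemma \ref{lem:mono}(ii) applies at each step. Using also Lemmas \ref{lem:euler} and \ref{lem:mono}(i), we obtain
\begin{equation*}
\sH(\zeta') + (1-m) \log 2 \leq \Phi(\omega'_{T_n}) \leq \Phi(\gamma \vee \zeta') \leq \Phi(\gamma) + \sH(\zeta' \given \zeta). \qedhere
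\end{equation*}
\end{proof}

\section{Lower bounds to Rokhlin entropy} \label{sec:lower}

Define $R = (-1)^{x(1)}$, so that $R_g = (-1)^{x(g)}$. If $\gamma$ is a partition and $M = \E[R \given \gamma]$, then convexity of $J$ gives
\begin{equation} \label{eqn:jensen}
\log 2 - \sH(\alpha \given \gamma) = \E \, J(M^2) \geq J(\E M^2).
\end{equation}
We use $\E M^2$ to measure how much $\gamma$ knows about $x(1)$. The first lemma stops the process of revealing a generating partition at a prescribed level of knowledge.

\begin{lem} \label{lem:stop}
Let $0 < \kappa < 1$, and let $\beta$ be a generating partition of $X$ with $\sH(\beta) < J(\kappa)$. Then there is a function $M : \Omega \to [-1,1]$, depending only on $(x,u)$, such that $\E M = 0$, $\E M^2 = \E RM = \kappa$, and
$$\sH(\beta) \geq J(\kappa) - \sum_{j=1}^m \E \prod_{s \in S_j} M_s.$$
\end{lem}

\begin{proof}
Put $q_n = \E \big( \E[R \given \beta_{T_n}]^2 \big)$. By (\ref{eqn:jensen}), $J(q_0) \leq \sH(\beta)$, so $q_0 < \kappa$. Since $\beta$ generates, $q_n \to 1$. Choose $n$ with $q_n < \kappa \leq q_{n+1}$, and write $\kappa = t q_{n+1} + (1-t) q_n$. Let $\zeta$ be the label partition recording whether $u(1) \leq t$. Let $\gamma \geq \zeta$ agree with $\beta_{T_{n+1}}$ on $\{u(1) \leq t\}$ and with $\beta_{T_n}$ elsewhere, and set $M = \E[R \given \gamma]$. Since $\zeta$ is independent of $x$, we have $\E M^2 = \kappa$. Also $\E M = \E R = 0$ and $\E RM = \E M^2$.

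The partition $\gamma$ lies between $\gamma_0 = \beta_{T_n} \vee \zeta$ and $\gamma_0 \vee d_{n+1} \cdot \gamma_0$. Lemma \ref{lem:mono} therefore gives
\begin{equation} \label{eqn:stop1}
\Phi(\gamma) \leq \Phi(\gamma_0) \leq \Phi(\beta_{T_n}) + \sH(\zeta) \leq \Phi(\beta) + \sH(\zeta) \leq \sH(\beta) + \sH(\zeta).
\end{equation}

Fix $j$. Let $P$ be the conditional law of $x|_{S_j}$ given $\gamma_{S_j}$. Let $Q$ be the product over $s \in S_j$ of the conditional laws of $x(s)$ given $s \cdot \gamma$. Both are $\gamma_{S_j}$-measurable random measures on $\F_2^{S_j}$, and
$$C_j(\alpha \vee \gamma) - C_j(\gamma) = \sum_{s \in S_j} \sH(s \cdot \alpha \given s \cdot \gamma) - \sH(\alpha_{S_j} \given \gamma_{S_j}) = \E \, \KL(P \| Q).$$
The measure $P$ is supported on the vectors of even weight, and $Q$ gives these vectors mass $\frac{1}{2}(1 + \prod_{s \in S_j} M_s)$. By (\ref{eqn:kl1}) and the inequality $\log(1+y) \leq y$,
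\begin{equation} \label{eqn:stop2}
C_j(\alpha \vee \gamma) - C_j(\gamma) \geq \log 2 - \E \prod_{s \in S_j} M_s.
\end{equation}
Moreover $h_{A,\PP}(\alpha \vee \gamma) \leq h_{A,\PP}(\gamma) + \sH(\alpha \given \gamma)$. Combining this with Corollary \ref{cor:floor}, (\ref{eqn:stop1}), and (\ref{eqn:stop2}), we get
\begin{align*}
\sH(\zeta) + (1-m) \log 2 & \leq \Phi(\alpha \vee \gamma)\\
& \leq \sH(\beta) + \sH(\zeta) + \sH(\alpha \given \gamma) - m \log 2 + \sum_{j=1}^m \E \prod_{s \in S_j} M_s.
\end{align*}
Cancel the common terms and apply (\ref{eqn:jensen}).
\end{proof}

The next lemma bounds the error term uniformly in $M$. The point is that Corollary \ref{cor:floor} allows only a bounded amount of correlation, to be shared among all $m$ checks.

\begin{lem} \label{lem:corr}
Let $M : \Omega \to [-1,1]$ depend only on $(x,u)$ and satisfy $\E M = 0$ and $\E M^2 = \E RM = \kappa > 0$. Let $N$ be a positive integer and put $\kappa_1 = \kappa + 1/(4N^2)$. If $\theta = -\log(m \kappa_1^k)$ is positive, then
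$$\sum_{j=1}^m \E \prod_{s \in S_j} M_s \leq \frac{2 + \log(2N+1)}{\theta}.$$
\end{lem}

\begin{proof}
Round $M$ at random by setting $\xi = \lfloor NM + u'(1) \rfloor / N$. Almost surely $\xi$ takes one of $2N+1$ values in $[-1,1]$. Given $(x,u)$, the variables $\xi_g$ are independent, with means $M_g$ and variances at most $1/(4N^2)$. Hence
$$\E \prod_{s \in S_j} M_s = \E \prod_{s \in S_j} \xi_s, \qquad \E \xi = 0, \qquad \E R \xi = \kappa, \qquad \E \xi^2 \leq \kappa_1.$$
We also write $\xi$ for the partition into level sets of $\xi$.

Let $\pi$ be the law of $(R,\xi)$ and let $P_j$ be the law of $(R_s,\xi_s)_{s \in S_j}$. Let $Q_j$ be the measure with density $1 + \prod_s R_s$ with respect to $\pi^{S_j}$. It is a probability measure because $\E R = 0$. The density equals $2$ on the support of $P_j$, so $\KL(P_j \| Q_j) = C_j(\alpha \vee \xi) - \log 2$. Corollary \ref{cor:floor}, with $\zeta$ trivial, gives
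\begin{equation} \label{eqn:budget}
\sum_{j=1}^m \KL(P_j \| Q_j) \leq h_{A,\PP}(\alpha \vee \xi) - \log 2 \leq \sH(\xi) \leq \log(2N+1).
\end{equation}

Put $Z = \prod_{s \in S_j} \xi_s$. Then
$$\int Z \, dQ_j = (\E \xi)^k + (\E R\xi)^k = \kappa^k, \qquad \int Z^2 \, dQ_j \leq 2 \kappa_1^k.$$
Since $|Z| \leq 1$, we have $e^{\theta Z} \leq 1 + \theta Z + (e^\theta - 1 - \theta) Z^2$. Therefore
$$\log \int e^{\theta Z} \, dQ_j \leq \theta \kappa^k + 2 (e^\theta - 1 - \theta) \kappa_1^k \leq 2 e^\theta \kappa_1^k = \frac{2}{m}.$$
By (\ref{eqn:kl2}), $\theta \int Z \, dP_j \leq \KL(P_j \| Q_j) + 2/m$. Sum over $j$ and apply (\ref{eqn:budget}).
\end{proof}

Since $G \acts (X,\mu)$ is ergodic, the two lemmas combine to give an explicit bound.

\begin{thm} \label{thm:lower}
Let $0 < \kappa < 1$, let $N$ be a positive integer, and put $\kappa_1 = \kappa + 1/(4N^2)$. If $m \kappa_1^k < 1$, then
$$h_G(X,\mu) \geq J(\kappa) - \frac{2 + \log(2N+1)}{-\log(m \kappa_1^k)}.$$
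\end{thm}

We now show that this bound is asymptotically exact. Only the lower bound is needed in later sections.

\begin{lem} \label{lem:upper}
Let $0 < \kappa < 1$ and put $\eta = \exp(-m \kappa^{k-1}/2)$. If $\eta \leq 1/2$, then $h_G(X,\mu) \leq J(\kappa) + \sH_2(\eta)$.
\end{lem}

\begin{proof}
Let $\mathcal{L}$ be the $\sigma$-algebra generated by the labels. Bernoulli shifts satisfy (\ref{eqn:prod}) by \cite[Corollary 1.3]{S16}, so it suffices to bound $h_G(\Omega,\PP \given \mathcal{L})$.

Fix $\epsilon > 0$ and put $p = (1 - \sqrt{\kappa})/2$. For large $n$, a random choice of centers covers $\F_2^n$ by at most $e^{n(J(\kappa) + \epsilon)}$ Hamming balls of radius $pn$. Fix such a cover. The orbit relation of $A \acts [0,1]^A$ has a measurable subrelation whose classes have size $n$ \cite[Section 7]{KM}. We may therefore partition each coset $gA$ into ordered blocks of size $n$, by an equivariant rule which reads only $u|_{gA}$.

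Let $b(g) \in \F_2$ be the indicator of $u'(g) \leq 1/2$, and set $w = x + b$. The variables $w(g)$ and $u(g)$, $g \in G$, are all independent. On each block replace $w$ by a nearest center, breaking ties by a fixed rule. Call the result $\hat{w}$ and set $e = w + \hat{w}$. Averaging over blocks gives $\PP(e(g) = 1) \leq p$. The restrictions of $e$ to distinct cosets of $A$ are independent, so the variables $e(s)$, $s \in \Lambda$, are independent.

Let $\beta$ record $\hat{w}$ on the block of $1$ when $1$ is the first element of its block, and nothing otherwise. Then $\sH(\beta \given \mathcal{L}) \leq J(\kappa) + \epsilon$, and $\hat{w} + b = x + e$ is measurable with respect to $\salg_G(\beta) \vee \mathcal{L}$. For each $j$, the sum of $x + e$ over $S_j \setminus \{1\}$ equals $x(1)$ with probability at least $\frac{1}{2}(1 + \kappa^{(k-1)/2})$, and these $m$ events are independent. By Hoeffding's inequality, the majority of the $m$ sums is wrong with probability at most $\eta$. Hence $\sH(\alpha \given \salg_G(\beta) \vee \mathcal{L}) \leq \sH_2(\eta)$. Apply Lemma \ref{lem:subadd} and let $\epsilon \to 0$.
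\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:limit}]
If $0 < \kappa < \lambda$, choose $N$ with $\kappa_1 < \lambda$. Then $m_i \kappa_1^{k_i} \to 0$, so Theorem \ref{thm:lower} shows that the limit inferior is at least $J(\kappa)$. If $\lambda < \kappa < 1$, then $m_i \kappa^{k_i - 1} \to \infty$, so Lemma \ref{lem:upper} shows that the limit superior is at most $J(\kappa)$. When $\lambda = 1$, use instead the bound $\sH(\alpha) = \log 2$. Now let $\kappa \to \lambda$.
\end{proof}

\section{Direct products} \label{sec:prod}

All upper bounds in this section come from solving the checks one after another. Given a check system for $G$, a {\pmp} action $G \acts (Y,\nu)$, and a Borel set $K \subseteq Y$, define
$$K^+ = K \cup \bigcup_{j=1}^m \ \bigcap_{s \in S_j \setminus \{1\}} s \cdot K.$$

\begin{lem} \label{lem:solve}
Let $G \acts (X,\mu)$ be the parity check shift. If the sets $K, K^+, K^{++}, \ldots$ exhaust $Y$, then
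$$h_G(X \times Y, \mu \times \nu \given \Borel(Y)) \leq \nu(K) \log 2.$$
\end{lem}

\begin{proof}
Let $\beta$ record $x(1)$ when $y \in K$, and nothing otherwise. Then $\sH(\beta \given \Borel(Y)) = \nu(K) \log 2$. Put $\cF = \salg_G(\beta) \vee \Borel(Y)$. If $\cF$ determines $x(1)$ on a set $K' \subseteq Y$, then it determines $x(s)$ on $s \cdot K'$. As $x(1) = \sum_{s \in S_j \setminus \{1\}} x(s)$, it then determines $x(1)$ on $(K')^+$. By induction $\alpha \subseteq \cF$, so $\cF = \Borel(X \times Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:prod}]
Fix $0 < \epsilon < \log 2$. By Theorem \ref{intro:limit}, there is $k$ such that every parity check shift of type $(k,1)$ has Rokhlin entropy greater than $\log 2 - \epsilon$. Let $G_1 = A * \Lambda$ be a finite-index subgroup with a check system of this type, taking $G_1 = G$ if $G$ is free of rank at least $k$. Let $G_1 \acts (X_1,\mu_1)$ be the parity check shift, and let $G \acts (X,\mu)$ be the induced action. Lemma \ref{lem:ind} gives $h_G(X,\mu) > 0$.

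Define $\phi : G_1 \to \Z$ by killing $A$ and sending each element of $S_1 \setminus \{1\}$ to $1$. Let $N_r$ be the normal core in $G$ of $\phi^{-1}(r! \, \Z)$, and let $Y_0$ be the inverse limit of the finite actions $G \acts G/N_r$. Bowen proved that every free ergodic action of a non-amenable group has an extension of Rokhlin entropy zero \cite[Theorem 1.2]{B16}. Apply this to the product of $Y_0$ with a Bernoulli shift. Rokhlin entropy is the average of its values on ergodic components \cite{AS}, so we may pass to a component. We obtain a free ergodic action $G \acts (Y,\nu)$ which has $h_G(Y,\nu) = 0$ and factors onto $Y_0$.

Every $G_1$-orbit in $G/N_r$ is a copy of $G_1/N_r$. So there is a Borel map $c : Y \to \Z / r! \, \Z$ with $c(g \cdot y) = c(y) + \phi(g)$ for $g \in G_1$. The set $K = c^{-1}(0)$ has measure $1/r!$. We have $K^+ = c^{-1}(\{0,1\})$, $K^{++} = c^{-1}(\{0,1,2\})$, and so on. Applying Lemma \ref{lem:solve} and letting $r \to \infty$ gives $h_{G_1}(X_1 \times Y, \mu_1 \times \nu \given \Borel(Y)) = 0$. By Lemma \ref{lem:ind}, $h_G(X \times Y, \mu \times \nu \given \Borel(Y)) = 0$. Finally, Lemma \ref{lem:subadd} gives $h_G(X \times Y, \mu \times \nu) \leq h_G(Y,\nu) = 0$.
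\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:pinsk}]
The first assertion is immediate. For the second, $\Pi(\mu \times \nu) = \Borel(X \times Y)$ because the product has entropy zero. But $\Pi(\mu) \neq \Borel(X)$ because $h_G(X,\mu) > 0$. By independence, even $\Pi(\mu) \vee \Borel(Y)$ is smaller than $\Borel(X \times Y)$.
\end{proof}

We remark that when $G = G_1$ is free, it has a left-invariant order in which $\phi(g) > 0$ implies $g < 1$. For this order $x(1)$ is determined by its past, although $h_G(X,\mu) > 0$. So the random past in Seward's upper bound \cite[Theorem 1.4]{S16} cannot be replaced by an arbitrary invariant one. This contrasts with the amenable case \cite{AMR}.

For the partial converse we need to find free generators in prescribed positions.

\begin{lem} \label{lem:pong}
Let $G$ be a free group, let $k \geq 2$, and let $t_1, \ldots, t_r$ be pairwise non-commuting elements, where $r = k^2 + 4k$. For all sufficiently large $n$ and every $g \in G$, there are $k$ elements of the form $g t_p^n t_q^n$ which freely generate a free group of rank $k$.
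\end{lem}

\begin{proof}
The axes of the $t_l$ in the Cayley tree have $2r$ distinct ends. Choose pairwise disjoint half-trees $B_l^+$ and $B_l^-$ around the attracting and repelling ends of $t_l$. For large $n$, each $t_l^n$ maps the complement of $B_l^-$ into $B_l^+$. So for $p \neq q$, the element $g t_p^n t_q^n$ maps the complement of $B_q^-$ into $g B_p^+$.

Split the indices into two sets $I_1, I_2$ of size $k$ and a set $I_3$ of size $k^2 + 2k$. For $p \neq p'$, at most one of the disjoint subtrees $B_q^-$ meets both $g B_p^+$ and $g B_{p'}^+$, since it must then contain the geodesic joining them. Thus at most $k^2$ of the sets $B_q^-$ meet both $\bigcup_{p \in I_1} g B_p^+$ and $\bigcup_{p \in I_2} g B_p^+$. Consequently, one of these two unions is disjoint from $B_q^-$ for at least $k$ indices $q \in I_3$. We obtain $2k$ distinct indices $p_i, q_i$ for which the sets $g B_{p_i}^+$ and $B_{q_i}^-$ are all disjoint. The ping-pong lemma applies to the elements $g t_{p_i}^n t_{q_i}^n$.
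\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:conv}]
Suppose the conclusion fails. We claim that there is $c > 0$ with the following property. For every $r$ there are pairwise non-commuting $t_1, \ldots, t_r \in G$ such that, for every $\eta > 0$, there are arbitrarily large $n$ and sets $U \subseteq Y$ with
$$\nu(U)(1 - \nu(U)) \geq c \quad \text{and} \quad \nu(t_l^n \cdot U \symd U) < \eta \ \text{ for all } l.$$
If a non-abelian subgroup is not strongly ergodic, choose the $t_l$ in that subgroup and take $U$ from an asymptotically invariant sequence. If $Y$ is not weakly mixing, fix a non-trivial set $U$ in a non-trivial compact factor. On that factor the $t_l$ act through a compact group, so $(t_1^n, \ldots, t_r^n)$ returns arbitrarily close to the identity for arbitrarily large $n$. This proves the claim.

Choose $k$ so that all parity check shifts of type $(k,1)$ have Rokhlin entropy greater than $(1 - c/4) \log 2$. Apply the claim with $r = k^2 + 4k$, with $\eta = c/(8k)$, and with $n$ large enough for Lemma \ref{lem:pong}. By the mean ergodic theorem there is $g \in G$ with $\nu(U \setminus g \cdot U) \geq c/2$. Lemma \ref{lem:pong} provides free generators $s_1, \ldots, s_k$ with $\nu(s_i \cdot U \symd g \cdot U) < 2\eta$. So the set $E = U \setminus \bigcup_i s_i \cdot U$ has measure at least $c/4$, and it is disjoint from every $s_i \cdot E$.

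By M. Hall's theorem \cite[Section I.3]{LS}, the $s_i$ belong to a free basis of a finite-index subgroup $G_1$. Put $S_1 = \{1, s_1, \ldots, s_{k-1}\}$, and let $A$ be generated by $s_k$ and the remaining basis elements. Let $G_1 \acts (X_1,\mu_1)$ be the parity check shift. The set $K = Y \setminus E$ has $K^+ = Y$, so Lemma \ref{lem:solve} gives
$$h_{G_1}(X_1 \times Y, \mu_1 \times \nu \given \Borel(Y)) \leq (1 - c/4) \log 2 < h_{G_1}(X_1,\mu_1).$$
By Lemma \ref{lem:ind}, the induced action of $G$ violates (\ref{eqn:prod}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:temp}]
Fix a large integer $N$ and put $\lambda = 2^{-9N/10}$. For a large integer $l$, put $k = 5l + 1$ and $m = \lfloor \lambda^{-k} \rfloor$. Assume that $G$ has rank greater than $m(k-1)$, and let $G \acts (X,\mu)$ be a parity check shift of type $(k,m)$. For large $l$, Theorem \ref{intro:limit} gives $h_G(X,\mu) \geq \lambda/3$.

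Divide each $S_j \setminus \{1\}$ into $l$ blocks of size $5$, and choose an element $r_B$ in each block $B$. The elements $r_B$ and $r_B^{-1} s$, for $s \in B \setminus \{r_B\}$, form a free basis of $\Lambda$. So the sets $r_B^{-1} B$ form a second check system, of type $(5,ml)$, in which the role of $A$ is played by the group generated by $A$ and the $r_B$. Let $(Y,\nu)$ be the $N$-th power of its parity check shift, viewed inside $(\F_2^N)^G$. By Lemma \ref{lem:mix}, both actions have the stated freeness, mixing, and spectral properties.

The blocks are checks of the second system, and they lie in distinct branches. So the events $y|_B = 0$ are independent, and each has probability $2^{-4N}$ by Lemma \ref{lem:rank}. Put $K_0 = \{y : y(1) = 0\}$. Then $\nu(K_0) = 2^{-N}$. With $K_0^+$ formed using the first check system,
$$\nu(Y \setminus K_0^+) \leq (1 - 2^{-4lN})^m.$$
This tends to $0$ as $l \to \infty$, because $m \geq 2^{9lN/2}$. Lemma \ref{lem:solve}, applied to $K = K_0 \cup (Y \setminus K_0^+)$, shows that for large $l$
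$$h_G(X \times Y, \mu \times \nu \given \Borel(Y)) \leq 2^{-N} \leq 3 \cdot 2^{-N/10} \cdot h_G(X,\mu).$$
It suffices to take $N$ with $3 \cdot 2^{-N/10} < \epsilon$.
\end{proof}

\section{Actions of finite-index subgroups} \label{sec:sub}

Here we choose the checks so that each coordinate is a sum of coordinates indexed by the subgroup.

\begin{proof}[Proof of Theorem \ref{intro:sub}]
Let $\Delta$ be the normal core of $\Gamma$ and put $m = |G : \Delta|$. Choose $k$ so that all parity check shifts of type $(k,m)$ have Rokhlin entropy at least $(1+\epsilon)^{-1} \log 2$. Let $p > mk$ be prime, and let $G_1$ be the kernel of a surjection $G \to \Z/p\Z$. Then $G_1 \Delta = G$, and $G_1$ has rank greater than $mk$.

Fix a free basis of $G_1$, and a non-empty set $B_0$ of at most $m$ basis elements whose images generate $G/\Delta$. Select $m(k-1)$ other basis elements. Multiplying them on the right by elements of $\langle B_0 \rangle$ produces another basis, and we can arrange that exactly $k-1$ of the modified elements lie in each coset $q \in G/\Delta$. Let $S_q$ consist of these $k-1$ elements and $1$. Let $A$ be generated by the unselected basis elements. This is a check system of type $(k,m)$ for $G_1$. Let $G_1 \acts (X_1,\mu_1)$ be its parity check shift.

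Given $g \in G_1$, take $q = g^{-1} \Delta$. Then $gs \in \Delta \cap G_1$ for all $s \in S_q \setminus \{1\}$, and $x(g)$ is the sum of these coordinates $x(gs)$. So $\alpha$ is a generating partition for the action of $\Gamma \cap G_1$, and $h_{\Gamma \cap G_1}(X_1,\mu_1) \leq \log 2$. This action is ergodic by Lemma \ref{lem:mix}.

Let $G \acts (X,\mu)$ be induced from $G_1 \acts (X_1,\mu_1)$. Since $\Gamma$ is transitive on $G/G_1$, the action $\Gamma \acts (X,\mu)$ is induced from the index $p$ subgroup $\Gamma \cap G_1$. Lemma \ref{lem:ind} gives
$$h_G(X,\mu) \geq \frac{\log 2}{(1+\epsilon) p} \quad \text{and} \quad h_\Gamma(X,\mu) \leq \frac{\log 2}{p}.$$
Both actions are ergodic, and a generating partition for $\Gamma$ is one for $G$. So $h_G(X,\mu) \leq h_\Gamma(X,\mu)$.
\end{proof}

\section{Sofic entropy} \label{sec:sofic}

To bound sofic entropy we must bound the number of solutions to the checks on an arbitrary finite model. We do so by showing that the checks span a subspace which is close to most vectors. Bounding the size of a parity check code through its coset leaders is a known technique in coding theory; see \cite{IS}.

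Fix a check system of type $(k,m)$. If $\Lambda$ acts on the right on a finite set $W$, we say that $x \in \F_2^W$ \emph{violates} the check $(v,j)$ when $\sum_{s \in S_j} x(v \cdot s) \neq 0$.

\begin{lem} \label{lem:count}
Assume that $k$ is odd, $0 < \delta < 1/2$, and $m \delta^{(k+1)/2} \geq 2k^2$. Let $W_i$ be finite right $\Lambda$-sets on which each non-identity element fixes $o(|W_i|)$ points, and let $\eta_i \to 0$. Then the number of $x \in \F_2^{W_i}$ violating at most $\eta_i |W_i|$ checks is at most $\exp((\sH_2(\delta) + o(1)) |W_i|)$.
\end{lem}

\begin{proof}
We first describe a random procedure on $\Lambda$. Let $b_0 \in \F_2^\Lambda$ have independent uniform coordinates. Independently, mark each check with probability $k^{-2}$. In round $j = 1, \ldots, m$, \emph{select} the check $g S_j$ if it is marked, no other marked check $g' S_j$ meets it, and $b_{j-1}$ equals $1$ on more than half of it. Obtain $b_j$ by flipping $b_{j-1}$ on the selected checks, which are disjoint. By invariance, $\delta_j = \PP(b_j(g) = 1)$ does not depend on $g$.

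The value $b_{j-1}(g)$ depends only on initial bits and marks inside the coset $g \langle S_1, \ldots, S_{j-1} \rangle$, and it does not depend on the marks used in round $j$. The sites of $S_j$ lie in distinct such cosets, so the values of $b_{j-1}$ on $S_j$ are independent. Fewer than $k^2$ other translates of $S_j$ meet $S_j$. Hence
$$\PP(S_j \text{ is selected}) \geq k^{-2} (1 - k^{-2})^{k^2} \delta_{j-1}^{(k+1)/2} \geq \frac{\delta_{j-1}^{(k+1)/2}}{4k^2}.$$
Flipping a selected check lowers the number of ones by at least one. Summing over the $k$ translates of $S_j$ which contain $1$, and using invariance, we get
$$\delta_j - \delta_{j-1} = \E \Big[ \mathbf{1}_{\{S_j \text{ is selected}\}} \sum_{s \in S_j} (1 - 2 b_{j-1}(s)) \Big] \leq - \frac{\delta_{j-1}^{(k+1)/2}}{4k^2}.$$
If $\delta_m > \delta$ then all $\delta_j > \delta$, and so $\delta_m \leq 1/2 - m \delta^{(k+1)/2} / (4k^2) \leq 0$, which is absurd. Thus $\delta_m \leq \delta$.

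Now run the same procedure on $W_i$. Selecting the check $(v,j)$ means adding the vector $\sum_{s \in S_j} \mathbf{1}_{v \cdot s}$. Let $L_i \subseteq \F_2^{W_i}$ be the span of all these vectors, so that $b_m + L_i = b_0 + L_i$. The value of $b_m$ at a point depends on a neighborhood of bounded radius, and all but $o(|W_i|)$ points have the same neighborhood as in $\Lambda$. So the expected proportion of ones in $b_m$ tends to $\delta_m$. Since the coset $b_0 + L_i$ is uniformly distributed and is a function of $b_m$,
$$\log |\F_2^{W_i} / L_i| \leq \sH(b_m) \leq (\sH_2(\delta) + o(1)) |W_i|.$$
The left side is the logarithm of the number of $x$ violating no check. Any prescribed set of violated checks is realized by at most this many $x$, and there are $e^{o(|W_i|)}$ sets of at most $\eta_i |W_i|$ checks.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:sofic}]
Choose $0 < \lambda < 1/2$ so small that $\delta = 2\lambda^2$ satisfies $\sH_2(\delta) \leq \epsilon \lambda / 3$. Let $k$ be large and odd, and put $m = \lfloor \lambda^{-k} \rfloor$. Then
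$$m \delta^{(k+1)/2} \geq \lambda \cdot 2^{(k-1)/2} \geq 2k^2.$$
Let $G_1 \leq G$ be a subgroup of finite index $n$ with a check system of type $(k,m)$, and let $G \acts (X,\mu)$ be induced from its parity check shift $(X_1,\mu_1)$. For large $k$, Theorem \ref{intro:limit} and Lemma \ref{lem:ind} give
$$\frac{\lambda}{3n} \leq h_G(X,\mu) \leq \frac{\log 2}{n}.$$
We will show that $h_G^\Sigma(X,\mu) \leq \sH_2(\delta)/n$ for every $\Sigma$.

Realize $X$ inside $\{0,1,*\}^G$ by extending each point of $X_1$ by the symbol $*$ outside $G_1$ and taking all translates. Suppose that $h_G^\Sigma(X,\mu) > h$ for a real number $h$. After passing to a subsequence, there are sets $\mathcal{M}_i \subseteq \{0,1,*\}^{V_i}$ of size at least $e^{h |V_i|}$ whose empirical measures converge uniformly to $\mu$.

Call $\{v : z(v) \neq *\}$ the support of $z$. The indicator functions of the supports of the members of $\mathcal{M}_i$ are models for the finite action $G \acts G/G_1$. An ergodic action with infinite stabilizers has sofic entropy at most $0$ \cite{M16}, so only $e^{o(|V_i|)}$ supports occur. Let $W_i$ be the most frequent one. Then $|W_i| / |V_i| \to 1/n$.

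For each basis element $s$ of $\Lambda$, all but $o(|V_i|)$ points $v \in W_i$ have $v \cdot s \in W_i$. Extend each of these partial injections to a permutation of $W_i$. This defines a right action of $\Lambda$ on $W_i$, in which each fixed group element agrees with the sofic approximation outside $o(|W_i|)$ points. In particular, each non-identity element fixes $o(|W_i|)$ points. The members of $\mathcal{M}_i$ with support $W_i$ violate $o(|W_i|)$ checks, uniformly. Lemma \ref{lem:count} gives $h \leq \sH_2(\delta)/n$, as required.

It remains to find $\Sigma$ with $h_G^\Sigma(X,\mu) \geq 0$. Free groups have property MD, meaning that inverse limits of finite actions are weakly dense among all {\pmp} actions \cite{K12}. Hence $\mu$ is a weak$^*$ limit of empirical measures of labelings of finite $G$-sets $V_i$. For $g \neq 1$, the set of points of $\{0,1,*\}^G$ fixed by $g$ is closed and $\mu$-null, so $g$ fixes $o(|V_i|)$ points of $V_i$. Thus the $V_i$ form a sofic approximation $\Sigma$, and $h_G^\Sigma(X,\mu) \geq 0$.
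\end{proof}

We remark that the sofic entropy can also be made strictly positive. Taking a product with a Bernoulli shift of small base entropy adds that base entropy to $h_G^\Sigma$ \cite{B10b}, and it does not lower the Rokhlin entropy \cite[Corollary 1.3]{S16}.

\begin{thebibliography}{99}

\bibitem{AMR}
A. Alpeev, T. Meyerovitch, and S. Ryu,
\textit{Predictability, topological entropy and invariant random orders}, Proc. Amer. Math. Soc. 149 (2021), 1443--1457.

\bibitem{AS}
A. Alpeev and B. Seward,
\textit{Krieger's finite generator theorem for actions of countable groups III}, Ergodic Theory Dynam. Systems 41 (2021), no. 10, 2881--2917.

\bibitem{A16}
T. Austin,
\textit{Additivity properties of sofic entropy and measures on model spaces}, Forum Math. Sigma 4 (2016), e25.

\bibitem{ABS}
T. Austin, L. Bowen, and C. Shriver,
\textit{Algebraic dynamical systems from LDPC codes satisfy a strong negation of the weak Pinsker property}, arXiv:2312.17387.

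\bibitem{BS}
\'{A}. Backhausz and B. Szegedy,
\textit{On large-girth regular graphs and random processes on trees}, Random Structures Algorithms 53 (2018), 389--416.

\bibitem{B10a}
L. Bowen,
\textit{A measure-conjugacy invariant for free group actions}, Ann. of Math. 171 (2010), 1387--1400.

\bibitem{B10b}
L. Bowen,
\textit{Measure conjugacy invariants for actions of countable sofic groups}, J. Amer. Math. Soc. 23 (2010), 217--245.

\bibitem{B10c}
L. Bowen,
\textit{Non-abelian free group actions: Markov processes, the Abramov--Rohlin formula and Yuzvinskii's formula}, Ergodic Theory Dynam. Systems 30 (2010), 1629--1663.

\bibitem{B16}
L. Bowen,
\textit{Zero entropy is generic}, Entropy 18 (2016), no. 6, 220. arXiv:1603.02621.

\bibitem{BGV}
B. Bursics, J. Greb\'{i}k, and Z. Vidny\'{a}nszky,
\textit{A counterexample to the subgraphings approximate the cost problem}, arXiv:2611.20262.

\bibitem{H21}
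B. Hayes,
\textit{Relative entropy and the Pinsker product formula for sofic groups}, Groups Geom. Dyn. 15 (2021), 413--463.

\bibitem{IS}
E. Iceland and A. Samorodnitsky,
\textit{On coset leader graphs of LDPC codes}, IEEE Trans. Inform. Theory 61 (2015), 4158--4163.

\bibitem{K12}
A. Kechris,
\textit{Weak containment in the space of actions of a free group}, Israel J. Math. 189 (2012), 461--507.

\bibitem{KM}
A. Kechris and B. Miller,
Topics in Orbit Equivalence. Lecture Notes in Math. 1852, Springer, Berlin, 2004.

\bibitem{KRU}
S. Kudekar, T. Richardson, and R. Urbanke,
\textit{Threshold saturation via spatial coupling: why convolutional LDPC ensembles perform so well over the BEC}, IEEE Trans. Inform. Theory 57 (2011), 803--834.

\bibitem{LS}
R. Lyndon and P. Schupp,
Combinatorial Group Theory. Springer, Berlin, 1977.

\bibitem{M16}
T. Meyerovitch,
\textit{Positive sofic entropy implies finite stabilizer}, Entropy 18 (2016), no. 7, 263.

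\bibitem{OAI}
OpenAI,
\textit{A group without fixed price}, preprint, October 2026. \url{https://github.com/openai/math}.

\bibitem{S16}
B. Seward,
\textit{Weak containment and Rokhlin entropy}, arXiv:1602.06680.

\bibitem{S19}
B. Seward,
\textit{Krieger's finite generator theorem for actions of countable groups I}, Invent. Math. 215 (2019), no. 1, 265--310.

\end{thebibliography}

\end{document}
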